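# Plane curves with prescribed singularities and arbitrarily many nodes

Claude

*Autonomous unpublished manuscript*

## Introduction

The plane curves of degree $d$ form a projective space $\mathbb P^N$. Prescribing their singularities cuts this space into locally closed pieces, the equisingular families. When such a family is irreducible, any two of its members can be deformed into each other without changing the singularities. The degree and the local types then determine how the curve sits in the plane.

Given topological types $S_1,\dots,S_r$, we write $V_d(S_1,\dots,S_r,nA_1)$ for the family of irreducible curves of degree $d$ with $r$ singular points of these types, $n$ further ordinary nodes, and no other singularity.

*We work over $\mathbb C$ throughout.*

### The Severi problem

Severi asserted that the families of nodal curves are irreducible, and Harris proved it.

**Theorem ([Ha]).** *The family $V_d(nA_1)$ is irreducible for $0\le n\le\binom{d-1}2$.*

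Zariski's sextics with six cusps show that this fails for other singularities. One may still ask whether it survives the addition of fixed singularities when the degree is large. With no restriction on the number of nodes, this was known in the following cases.

**Theorem ([Ra], [Ka1]).** *The family $V_d(S_1,\dots,S_r,nA_1)$ is irreducible or empty if the $S_i$ consist of one ordinary multiple point. The same holds for at most three ordinary cusps, except possibly for three cusps in degree $5$ or $6$.*

The other criteria restrict $n$. Kang [Ka2] treats $\kappa$ cusps when the genus is at most $(d+1)/2-\kappa$. Greuel, Lossen and Shustin [GLS1] allow arbitrary singularities, but their inequality requires $n<2d^2/25$, whereas $n$ ranges up to about $d^2/2$. See [GLS2] for a survey. These criteria leave out most values of $n$, already for four cusps.

Our main result covers all singularities and all $n$. Define the *weight* of a singularity of Milnor number $\mu$ and multiplicity $e$ by
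$$w(S)=\mu+3-(e-2)^2 .$$

**Theorem A.** *Let $S_1,\dots,S_r$ be topological types of plane curve singularities, with $r\geq1$, and let $d\ge4\sum w(S_i)$. Then $V_d(S_1,\dots,S_r,nA_1)$ is non-empty and irreducible for every $n$ with $0\le n\le\binom{d-1}2-\sum\delta(S_i)$.*

In particular, the curves of degree $d\ge20\kappa$ with $\kappa$ cusps and any given number of nodes form an irreducible family. The linear dependence on the weight cannot be improved (Section 7).

### Curves with prescribed jets

A *multijet* $j$ is a finite list of non-constant maps $j_i:\operatorname{Spec}\mathbb C[\zeta]/(\zeta^{m_i})\to\mathbb P^2$. If $j_i$ has multiplicity $n_i$, the *weight* of $j$ is $c=\sum(m_i+n_i-1)$. We call $j$ *sufficient* if all the multigerms with these jets parametrise reduced curve germs with the same total delta invariant $\delta(j)$.

Let $M_{d,g}(j)$ be the space of degree $d$ maps $f:(C,p_1,\dots,p_k)\to\mathbb P^2$ from smooth pointed curves of genus $g$ which are birational onto their image and have jet $j_i$ at $p_i$ in some local parameter.

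**Theorem B.** *Let $j$ be a sufficient multijet of weight $c\ge4$, and let $d\ge4c$. For $0\le g\le\binom{d-1}2-\delta(j)$, the space $M_{d,g}(j)$ is non-empty and irreducible, of dimension $3d+g-1-c$.*

We follow the plan of Severi and Harris, which is to degenerate to rational curves and then use the monodromy of their nodes. The difficulty is that a limit curve may have small or multiple components which carry the singularities and have obstructed deformations. We do not classify these components. We show that the remaining ones move freely, and that a node which they acquire can be lifted to the original family.

### Organisation of the paper

Section 1 introduces free families and states a degeneration theorem for them. Section 2 describes their limits, and Section 3 lifts nodes from a limit. Section 4 treats toric families, and Section 5 reduces the general case to them. Theorems A and B are proved in Section 6. Section 7 discusses the bound.

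## 1. Families of plane curves and their tangent spaces

This section fixes the language and states Theorem 1.5, whose proof occupies Sections 2 to 5.

### 1.1. The characteristic map

A *family* consists of a smooth irreducible variety $T$, a smooth proper family of connected curves $C$ over $T$ with disjoint marked sections, and maps $f:C\to\mathbb P^2$ of degree $d$. We put $H=f^*\mathcal O(1)$ and write $K$ or $\omega$ for the dualising sheaf. The image cycles define a map $T\to\mathbb P^N$. We freely shrink $T$ and pass to generically finite covers.

We write $\overline T$ for the closure of the image of $T$ in the space of pointed stable maps. A *model* of $T$ is a smooth projective variety $X$, generically finite over $T$, to which the family extends as a family $\pi$ of pointed stable maps. A prime divisor of $X$ is *visible* if its map to $\mathbb P^N$ is generically finite.

For a tangent vector $\xi$, put $\chi(\xi)=df\wedge\partial_\xi f$. This extends across the nodes because the total space is normal, and gives a map of vector bundles $\chi:TX\to\pi_*\omega(3H)$. We use two classical facts (see [CH, §2]). They hold for $\xi$ tangent to a subvariety of $X$ at a general point of that subvariety.

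**(F1)** The section $\chi(\xi)$ has no pole on the normalisation of any component, and it is zero on contracted components. On any other component it is pulled back from the normalised image, and it vanishes if and only if $\xi$ fixes that image to first order.

**(F2)** If local coordinates $x,y$ have constant orders $a,b$ along a section $p$, then
$$\chi(\xi)/xy=d\log x\;\partial_\xi\log y-d\log y\;\partial_\xi\log x$$
has at most a simple pole at $p$. Its residue is $-\xi(\log\lambda_p)$, where $\lambda_p=(x^b/y^a)(p)$.

**Lemma 1.1.** *Let $E\subset X$ be a prime divisor and $h$ a rational function with a zero or a pole along $E$. Let $\varepsilon$ be a unit at a general point of $E$, such that $(\chi,d\log\varepsilon)$ is injective on $TE$. Along an arc tending to this point from outside $E$, let $\xi$ be tangent vectors with $\xi h=0$. If $\chi(\xi)$ and $\xi(\log\varepsilon)$ converge, then $\xi$ converges to a vector tangent to $E$.*

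*Proof.* Locally $h$ is a power of an equation of $E$. Hence $\ker dh$ extends to a subbundle of $TX$ which restricts to $TE$, and $(\chi,d\log\varepsilon)$ embeds this subbundle near the point. ∎

If $E$ is visible, we can take $\varepsilon=1$ by (F1). The limit of $\chi(\xi)$ then has no residue at any node.

### 1.2. Free families

**Definition 1.2.** Let $Z$ be an effective divisor whose support is the set of marked points, and let $\Theta$ be a fixed plane curve. The family is *free* with respect to $(Z,\Theta)$ if:

- $f$ is birational onto its image and $T\to\mathbb P^N$ is generically finite;
- $f(Z)\subset\Theta$;
- the image of $\chi$ contains $H^0(K+3H-Z)$.

Its *defect* is $c=\deg Z$.

**Lemma 1.3.** *Consider a general member of a free family with $3d-c\ge4$.*

1. *The map $f$ is an immersion outside $Z$, and $f(C)$ has only ordinary nodes outside $f(Z)$. No point outside $Z$ maps to a point of the plane fixed in advance.*
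2. *Let $x$ be an affine coordinate, $r$ a marked point or a ramification point of $x$, and $b=x(r)$. If $\chi(\xi)=(x-b)\sigma$ with $\sigma\in H^0(K+2H-Z)$, then $\xi b=0$.*

*Proof.* A failure of (1) would impose a linear relation on the values of all the $\chi(\xi)$ at no more than three points outside $Z$. This is impossible, since $K+3H-Z$ has degree at least $2g+2$.

For (2), suppose first that $r$ is unmarked. Then $\chi(\xi)(r)=-dy\cdot\xi b$, and $dy\neq0$ at $r$.

Now let $r$ have multiplicity $z>0$ in $Z$. We may assume that $f(r)$ moves along $\Theta$. Let $w$ be the contact order with $\Theta_{\rm red}$ at $r$. By (F2), every $\chi(\xi)$ has order at least $w-1$ at $r$, with equality exactly when $\xi$ moves $f(r)$. As $|K+3H-Z|$ has no base point, $z\ge w-1$. Our section has order at least $z+1$, so $\xi$ fixes $f(r)$. ∎

**Definition 1.4.** A free family *breaks* if $\overline T$ contains an irreducible subvariety whose general member has the following form. The domain has exactly one node $q$, and the map is birational onto its image. The point $f(q)$ is an ordinary node of the image and ranges over a dense subset of the plane. Finally, the domain is of one of two types:

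- **(N)** it is irreducible;
- **(T)** it is the union of a smooth curve and a line without marked points, called the *tail*.

Near such a map, $\overline T\to\mathbb P^N$ is finite, because the marked points lie over $\Theta$. Moreover $q$ persists along a divisor. So a family which breaks does so along a visible divisor.

**Theorem 1.5.** *A free family with $d\ge2$ and $d>3c$ breaks. Moreover, it breaks with no change in the multiplicities of $f$ at the marked points.*

## 2. Limits of free families

We show that in a limit of free families, all of the curve except a part of degree at most $c$ still moves freely. We twist by components of the special fibre, as in the theories of limit linear series [EH] and compactified Jacobians [Es].

### 2.1. Choosing a twist

For a subcurve $Y$ of a nodal curve, $\partial Y$ denotes the set of nodes joining $Y$ to its complement.

**Lemma 2.1.** *Let $A$ be a line bundle of positive degree on a family of nodal curves over a disc, with smooth total space and special fibre $C_0$. There is an effective divisor $F$ supported on $C_0$ such that:*

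1. *$\deg_U(A-F)\le0$ for every connected component $U$ of the support of $F$;*
2. *$\deg_Y(A-F)>-|\partial Y|$ for every non-empty subcurve $Y$.*

*Proof.* Put $\psi(k)=|k|(|k|+1)/2$. On the non-negative integer vectors $(F_v)$ indexed by the components, consider
$$\Phi(F)=\sum_vF_v\deg_vA+\sum_{\text{nodes }vv'}\psi(F_v-F_{v'}).$$
This function tends to $+\infty$, since $\deg A>0$. Choose a minimiser with $\sum F_v$ maximal.

We have $\deg_Y(A-F)=\deg_YA+\sum_{\partial Y}(F_{\rm in}-F_{\rm out})$. Therefore $\deg_U(A-F)=\Phi(F)-\Phi(F-1_U)\le0$. Since $\psi(k+1)-\psi(k)\le k+1$, we also have
$$0<\Phi(F+1_Y)-\Phi(F)\le\deg_Y(A-F)+|\partial Y|.\qquad∎$$

A non-zero section of $\mathcal O(F-A)|_{C_0}$ with support $Y$ would vanish on $\partial Y$, contradicting (2). Hence $H^1(C_0,\omega(A-F))=0$, and the sections of $\omega(A-F)|_{C_0}$ extend over the disc. The same holds after adding a nef bundle to $A$.

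### 2.2. The mobile components

Until the end of Section 3, $T$ is a free family with $d\ge2$ and $d>3c$. Let $S$ be a smooth curve with a local parameter $s$ at a point $0$, and let $\gamma:S\setminus\{0\}\to PGL_3$ be a morphism. Let $X$ be a model of the family $\gamma(s)\circ f$ over $T\times(S\setminus\{0\})$ on which the projection to the completion of $S$ is a morphism. Let $E_0$ be a visible component of the fibre over $0$. Put $\Theta_0=\lim\gamma(s)\Theta$.

**Proposition 2.2.** *The curve over a general point of $E_0$ has smooth components $C_1,\dots,C_l$, of degrees $d_i$, carrying effective divisors $Z_i$ with the following properties.*

1. *The support of $Z_i$ consists of the nodes and marked points on $C_i$.*
2. *When the images of all other components are fixed, $C_i$ moves in a family $T_i$. This family is free with respect to $Z_i$ and the union of $\Theta_0$ with those images.*
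3. *$\sum\deg Z_i+\left(d-\sum d_i\right)\le c$.*

*Proof.* Take an arc through a general point of $E_0$, resolve the total space, and apply Lemma 2.1 to $A=H-Z$. Let $U$ be the support of $F$. For a component $v\not\subset U$, let $e_v$ be its degree, and put $Z^0_v=(Z+F)|_v$ and $c_v=\deg Z_v^0$. By Lemma 2.1(1), every connected component of $U$ contains a marked point, and
$$\deg f|_U+\sum_{v\not\subset U}c_v\le c.\tag{2.1}$$

The sections of $\mathcal M=\omega(3H-Z-F)|_{C_0}$ extend over the arc. By freeness and Lemma 1.1 with $h=s$, their images in $H^0(\omega(3H))$ lie in $\chi(TE_0)$.

Call $v\not\subset U$ *mobile* if $3e_v-c_v\ge3$, and *poor* if $3e_v-c_v\le0$. On the normalisation of a mobile component, $K+3H-Z^0_v$ is very ample, and its sections extend by zero to sections of $\mathcal M$. By (F1), $f$ is birational on $v$, and these sections are tangent to motions of $v$ which fix all the other images.

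It remains to count the nodes of mobile components which are not on $U$. Let $q$ be any node not on $U$. By (F1), all sections of $\mathcal M$ vanish at $q$. By duality, $\mathcal N=\mathcal O(F+Z-3H)$ has a non-zero section $u_q$ on the partial normalisation at $q$. Its two values over $q$ differ, since $H^0(C_0,\mathcal N)=0$. It vanishes on the non-poor components outside $U$, where $\mathcal N$ has negative degree. So one branch at $q$ is poor, and in particular mobile components are smooth.

Let $Y$ be a connected component of the union of the poor components, with total invariants $e_Y$ and $c_Y$. Suppose that $k$ nodes join it to non-poor components outside $U$. The corresponding sections $u_q|_Y$ are independent. As $\mathcal N$ has non-negative degree on each component of $Y$,
$$k\le h^0(Y,\mathcal N)\le c_Y-3e_Y+1.$$
We claim that at most $c_Y-e_Y$ of these nodes lie on mobile components. This is clear if $e_Y\ge1$.

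If $e_Y=c_Y=0$, then $Y$ is contracted, unmarked and attached by a single node. By stability it has positive genus. A non-zero section of $\omega_Y$ extends by zero to $\mathcal M$, contradicting (F1). So this case does not occur.

If $e_Y=0$ and $c_Y\ge1$, then $Y$ contains a marked point or meets $U$. So the point $f(Y)$ lies on $\Theta_0$ or on a curve in $f(U)$. When the non-mobile images are fixed, it moves with at most one parameter. The values of $\chi(\xi)$ at the nodes of $Y$ are determined by the velocity of this point. But at two nodes on mobile components these values are independent, by very ampleness. So there is at most one such node, which proves the claim.

Take the $C_i$ to be the mobile components, and obtain $Z_i$ from $Z^0_{C_i}$ by adding the nodes not on $U$. Then (1) and (2) hold. A component outside $U$ which is neither mobile nor poor has $e_v\le c_v$. So (3) follows from the claim and (2.1). ∎

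We keep the twist $F$ for the next section. Its support does not contain $C_i$, and $(Z+F)|_{C_i}\le Z_i$.

## 3. Lifting a node from the limit

**Proposition 3.1.** *Suppose that $d_1\ge\deg Z_1+2$ and that the general family $T_1$ breaks. Then $T$ breaks, with no change in the multiplicities at the marked points.*

The node acquired by $C_1$ persists along a divisor of $X$. However, this divisor could lie over $s=0$, or carry further degenerations. We exclude both by following the critical values of a projection.

### 3.1. Critical values

The divisors along which the $T_1$ break lie in the locus where $C_1$ degenerates, which has finitely many components. They therefore sweep out a prime divisor $G_0\subset E_0$. It is generically finite over its image $\overline G\subset\mathbb P^N$. At a general point of $G_0$ we have a node $q$, and $f(q)$ is an ordinary node of the whole image cycle.

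Choose general affine coordinates $x,y$. After a base change, the ramification points of $x$ are sections. Exactly two of them, $r_+$ and $r_-$, specialise to $q$. Put
$$t=x(r_+)-x(r_-).$$
Let $b_1,b_2,\dots$ be the values of $x$ at the other ramification points and at the marked points. At a general point of $G_0$ they are finite and different from $x(q)$.

We modify $X$ so that the divisors of $s$, $t$, the $b_i-x(r_+)$ and the non-zero $b_i-b_j$ lie in a simple normal crossing divisor. We replace $E_0$ and $G_0$ by subvarieties dominating them.

Consider a point of $X$ over a general point of $\overline G$, where $s=0$ and $r_\pm$ meet in the node $q$. Call it *tame* if, near it, each $b_i-x(r_+)$ is a unit and each non-zero $h=b_i-b_j$ satisfies $h^k=\text{unit}\cdot s^l$ for some $k>0$ and $l\ge0$.

**Lemma 3.2.** *Near a tame point, the smoothing parameter of $q$ is a unit times $t^2$. For every other node, a power of the smoothing parameter is a unit times a positive power of $s$.*

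*Proof.* Separate the sections $b_i$ and $x(r_\pm)$ of the $x$-line by a family of trees of rational curves. Up to units, its smoothing parameters are $t$ and positive rational powers of $s$. After a base change, our curves extend to admissible covers of these trees [HM]. Each parameter upstairs is a root of a parameter downstairs.

The centre of projection is not on the image curve, so $f$ extends to the admissible covers. The stable model is obtained by contracting rational components, and contracting a chain multiplies its parameters. The only node which survives over the pair $x(r_\pm)$ is $q$. ∎

**Lemma 3.3.** *A general point of $G_0$ is tame.*

*Proof.* Given a non-zero $h=b_i-b_j$, choose $k>0$ and $l$ so that $u=h^k/s^l$ has order zero along $E_0$. By the normal crossing assumption, it is enough to show that $u|_{E_0}$ has order zero along $G_0$.

At a general point of $E_0$, let $\sigma\in H^0(C_1,K+H-Z_1)$. Extend it by zero to $\omega(H-Z-F)|_{C_0}$, and then over an arc. By freeness, $(x-b_i)(x-b_j)\sigma=\chi(\xi)$ with $\xi s=0$. By Lemma 1.3, $\xi b_i=\xi b_j=0$. Lemma 1.1 gives a limit vector $\xi_0$, tangent to $T_1$, with
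$$\xi_0u=0,\qquad\chi(\xi_0)=(x-b_i)(x-b_j)\sigma .$$

Now take an arc in $T_1$ tending to a general point of its breaking divisor. The bundle $H-Z_1$ has positive degree on each component of the limit of $C_1$. So we can choose $\sigma$ along this arc to converge to a section with non-zero residue at $q$. The limit of $\chi(\xi_0)$ then has a non-zero residue as well. If $u$ had a zero or a pole along $G_0$, this would contradict Lemma 1.1 for $T_1$ and $u$. ∎

### 3.2. A chain of divisors

*Proof of Proposition 3.1.* The *slope* of a component of $\{st=0\}$ is $\operatorname{ord}t/\operatorname{ord}s$, which is $\infty$ if $t$ vanishes on it and $s$ does not. The divisor $E_0$ has slope zero, and $G_0$ is a component of $E_0\cap E_1$ for some $E_1$ of positive slope.

We construct divisors $E_0,E_1,\dots$ of strictly increasing slopes, and components $G_\alpha\subset E_\alpha\cap E_{\alpha+1}$ which dominate $\overline G$ and whose general points are tame. Suppose that $G_{\alpha-1}$ has been constructed and that $E_\alpha$ has finite slope.

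*Step 1: a section with a residue at $q$.* By Lemma 3.2, the dual graph over $E_\alpha$ is the graph over $E_0$ with $C_1$ replaced by its degeneration. The degrees and the marked points are distributed in the same way. For each node other than $q$, the ratio of its thickness to $\operatorname{ord}s$ is unchanged.

Take a sufficiently ramified arc through a general point of $E_\alpha$ and resolve the total space. Transport $F$ to it by rescaling and interpolating linearly along the subdivided edges. Give it coefficient zero on the limit of $C_1$ and on the chain over $q$. Subdivision preserves the inequalities of Lemma 2.1(2).

Normalise one node over $q$, and consider a section of $\mathcal O(F+Z-H)$ on the resulting curve. This bundle has negative degree on each component of the limit of $C_1$, because $d_1\ge\deg Z_1+2$. So the section vanishes there and on the chain. It then vanishes everywhere, by Lemma 2.1(2). By duality, there is a section $\sigma$ of $\omega(H-Z)$ over the arc with non-zero residue at $q$.

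*Step 2: the fibres of $E_\alpha$.* Multiply $\sigma$ by a general conic and apply Lemma 1.1 with $h=s$. This shows that $E_\alpha$ is not visible. So it maps onto $\overline G$ with one-dimensional general fibres.

Choose $\varepsilon=t^k/s^l$, with $k>0$, of order zero along $E_\alpha$. It has a pole along $G_{\alpha-1}$, so it is non-constant on these fibres. Hence $(\chi,d\log\varepsilon)$ is injective on $TE_\alpha$.

*Step 3: the critical values are constant on the fibres.* Fix $i,j$ and write $(x-b_i)(x-b_j)\sigma=\chi(\xi)$ along the arc, with $\xi s=\xi b_i=\xi b_j=0$. Near $q$ choose coordinates $u,v$ with
$$uv=t^2/16,\qquad x=x_0+u+v,\qquad y=y_0+\beta u+\beta'v+\cdots.$$
Here $\beta\ne\beta'$, since the two branches are transverse. We have $\chi(\xi)=(\varrho+o(1))\,du/u$ with $\varrho\ne0$. The points $r_\pm$ are $u=v=\pm t/4$, and $\xi(x(r_\pm))=-(\chi(\xi)/dy)(r_\pm)$. Therefore
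$$t\cdot\xi t\longrightarrow-8\varrho/(\beta-\beta')\ne0 .$$
Thus $\chi(t^2\xi)$ tends to zero, while $t^2\xi(\log\varepsilon)$ has a non-zero limit. By Lemma 1.1, $t^2\xi$ converges to a non-zero vector tangent to the fibre of $E_\alpha\to\overline G$.

This vector kills $b_i$, and it kills the unit $(b_i-b_j)^{k'}/s^{l'}$ given by tameness along $G_{\alpha-1}$. So these functions are constant on the components of the general fibre. The same is true of $x(r_+)=x(q)$.

Let $G_\alpha$ be a component of the zero divisor of $\varepsilon|_{E_\alpha}$ which dominates $\overline G$. It lies on a divisor $E_{\alpha+1}$ of larger slope. None of the units in the definition of tameness acquires a zero or a pole along $G_\alpha$, so its general point is tame.

*Step 4: conclusion.* There are finitely many divisors, so the chain reaches some $E_\alpha$ of infinite slope. By Lemma 3.2, $q$ is the only node over its general point. The type is (N) or (T), as it is for $T_1$. No ramification point of $x$ tends to a marked point, so the multiplicities are unchanged.

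The map $(f(q),s):E_\alpha\dashrightarrow\mathbb P^2\times S$ dominates $S$, and the closure of its image contains $\mathbb P^2\times\{0\}$. It is therefore dominant. Restricting to a general value of $s$ shows that $T$ breaks. ∎

## 4. Finding nodes in toric families

We now treat the families to which the induction will reduce. We force a line to split off, following Harris and Caporaso–Harris [Ha, CH]. Related degenerations on toric surfaces are obtained by tropical methods in [CHT].

Let $L$ be the line at infinity of the $(x,y)$-plane. The two axes and $L$ form a triangle, whose complement is the torus. A *puncture* is a point of $C$ mapping to the triangle, and $P$ is the reduced divisor of punctures. By (F2), dividing by the equation of the triangle makes $\chi(\xi)$ a section of $K+P$.

A family of birational maps is *toric* if $\chi$ identifies its tangent space with $H^0(K+P)$ and every puncture is of one of the following kinds. Here $(a,b)$ denotes the orders of $(x,y)$.

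- *Upper*: a transverse intersection with $L$ away from the vertices.
- *Left*: $(a,b)=(1,0)$.
- *Right*: $(a,b)=(0,1)$.
- *Special*: $0\le a\le b$ and $a+b\ge2$.

Such a family is free, with $Z=\sum_{\rm special}(a+b-1)p$ and $\Theta=\{y=0\}$. Its closure is invariant under the torus, since its dimension is the largest possible for these punctures. The zeros of $x/y$ are exactly the left punctures. Let $\rho$ and $\eta$ be the numbers of right and special punctures.

**Proposition 4.1.** *A toric family with $d\ge2$ and $\rho>\eta$ breaks.*

### 4.1. A dimension count

In the rest of this section we mark all the punctures. In a stable limit, a component is *main* if it is neither contracted nor mapped into the triangle. A *block* is a connected component of the union of the other components.

Let $Y$ be a connected component of the preimage of a side. Intersecting the pull-back of the side with $Y$ gives the following rule.

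**(D)** *$Y$ contains a mark belonging to that side. If $Y$ is a curve, the total contact order of these marks equals $\deg f|_Y$ plus the total contact order of the branches attached to $Y$.*

In particular, a puncture of a main component is either a mark or a node on a block.

A block which covers $L$ contains a mark belonging to $y=0$, by (D). It also contains a left mark. To see this, blow up the family so that $x/y$ becomes a morphism. It has a zero on the cover of $L$. The connected component of the zero fibre through this point contains a left mark and maps into $x=0$.

Let $T'$ be either $T$, or a component of the subfamily in which the upper punctures map to fixed general points. In the first case all marks are called *loose*. In the second case the non-upper marks are. If there are $k$ loose marks, then $\dim T'=g-1+k$.

Consider the general stable map over a visible divisor $D$ of a model of $T'$. Call a block *inert* if it is contracted to a point of the torus or to one of the fixed points. Put
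$$w(Y)=p_a(Y)-1+\begin{cases}|\partial Y|&\text{if $Y$ is inert,}\\ \#\{\text{loose marks on }Y\}&\text{otherwise.}\end{cases}$$
By (D) and stability, $w(Y)\ge0$ always, and $w(Y)\ge1$ for inert blocks.

On a normalised main component $C_i$, let $P_i$ consist of the loose marks and the nodes on non-inert blocks. We call these its *loose punctures*. There is at least one, over $x=0$. Let $\nu$ be the number of nodes with both branches main.

**Lemma 4.2.** *We have $\nu+\sum w(Y)\le1$. If equality holds, then $\chi(TD)=\bigoplus H^0(C_i,K+P_i)$ and no block has $w(Y)=0$.*

*Proof.* By (F1) and (F2), $\chi$ embeds $TD$ in $\bigoplus H^0(C_i,K+P_i)$. The genus formula gives
$$g-1+k=\sum_i\big(g(C_i)-1+|P_i|\big)+\nu+\sum_Yw(Y).$$
The first sum is the dimension of the target, and $\dim D=g-2+k$. This proves the inequality, and surjectivity in the case of equality. Surjectivity has the following consequence.

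**(R)** *The residues at two distinct loose punctures cannot be in a fixed positive ratio on $TD$, unless each is the only loose puncture of its component.*

Suppose that equality holds and $w(Y)=0$. Then $Y$ is rational with one loose mark $p$. If it were not contracted, it would meet all three sides. By (D), it would then contain two loose marks or cover $L$, and covering $L$ also gives two loose marks. So $Y$ is contracted.

By stability and (D), $p$ is special and $Y$ has at least two nodes $q_1,q_2$. The monomial $x^b/y^a$ attached to $p$ has no zero or pole near $Y$ on the nearby curves. By the maximum principle it extends to a unit, which is constant on $Y$. By (F2), the residues at $q_1$ and $q_2$ are in a fixed positive ratio.

By (R), $q_1$ and $q_2$ are the only loose punctures of their components. Then $x/y$ is constant on both components, with the same value. Both therefore cover the line joining the origin to one fixed point. This contradicts (D), since only one mark, of order one, lies over that point. ∎

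Call a visible divisor of a model of $T$ *clean* if its general member has no block and exactly one node $q$. By Lemma 4.2, every visible divisor with $\nu\ge1$ is clean.

On a clean divisor the upper marks have distinct images, by (R). So the normalised components are mapped birationally, and they vary independently in toric families. Torus invariance shows that $f(q)$ ranges over a dense set. It is an ordinary node if there are two components, by transversality of general translates. If there is one component and $\rho\ge2$, it is an ordinary node by Lemma 1.3.

**Lemma 4.3.** *Suppose that a limit of $T$ has a node $q$ not over the axes. Suppose also that near $f(q)$ the image cycle is the reduced union of the two branches at $q$, both immersed. Then there is a clean divisor with the same vanishing cycle as $q$.*

*Proof.* Work at the corresponding point of the normalisation of the closure of the image of $T$ in $\mathbb P^N$. Over a small ball around $f(q)$, the nearby general curves are annuli. Under a general projection they are double covers of a disc, branched at two values $b_\pm$. The function $(b_+-b_-)^2$ is bounded, hence holomorphic, and it vanishes at our point. Its zero set gives a visible divisor along which the annulus is pinched.

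If the pinched point is in the torus, then $\nu\ge1$ and we are done. Otherwise it is on $L$, and by (D) it lies on a block. A block covering $L$ has an upper mark and two others, so it has $w\ge2$, which is impossible. A contracted block has two upper marks by (D), so equality holds in Lemma 4.2. Its two attached branches have the same value of $x/y$, which contradicts (R). ∎

### 4.2. Splitting off a line

**Lemma 4.4.** *A toric family with $\rho\ge2$ has a clean divisor.*

*Proof.* Fix the upper punctures, and let $p$ be a right puncture. The function $x(p)$ is non-constant on $T'$, so it has a pole along a visible divisor. There $p$ maps to a vertex of $L$. By (D), it lies on a block $Y$ covering $L$.

This block also contains a left mark. By Lemma 4.2, it is rational, has no further loose mark, and is the only block. Moreover $\nu=0$. Applying (D) to the two axes shows that $Y$ maps onto $L$ with degree one, and that no main component is attached to it at a vertex.

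A second right mark lies on a main component $C_1$, which is attached to $Y$ at a node $q$. The function $x/y$ is non-constant on $C_1$, so $C_1$ also has a left mark. Thus $|P_1|\ge3$ and $K+P_1$ is very ample. The point $f(q)$ moves, and by (R) no other main branch passes through it.

The branch of $C_1$ at $q$ is immersed. Otherwise, choose a parameter $\zeta$ in which the equation $1/y$ of $L$ is $\zeta^w$. Then $x/y=\text{const}+O(\zeta^2)$ throughout the divisor. By (F2), every element of $H^0(K+P_1)$ would have the form $(\text{const}+O(\zeta^2))\,d\zeta/\zeta$, contradicting very ampleness. So Lemma 4.3 applies. ∎

*Proof of Proposition 4.1.* We use induction on $d$. The hypotheses imply $\rho\ge2$, so there is a clean divisor. If its general member is irreducible, we have type (N).

Otherwise write it as $C_1\cup C_2$, where $\rho>\eta$ holds on $C_1$. If $C_1$ is a line, it has no special puncture and we have type (T). If not, its family breaks by induction, at a node $q$ which we may take off $C_2$. We conclude by Lemma 4.3, unless the limit of $C_1$ is a curve $C_1'$ with a tail $\Lambda$, and $C_2$ is attached to $\Lambda$.

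In that case $C_1'$, $\Lambda$ and $C_2$ vary independently. The curve $C_1'$ has a right puncture: it has at least as many of them as special punctures, and if it has no special puncture their number is its degree. So it has right, left and upper punctures. Its general translate therefore meets $C_2$ transversally at a point of the torus.

Move $\Lambda$ to a general line through this point, in such a way that both nodes tend to it. The stable limit consists of $C_1'$, $\Lambda$ and $C_2$ attached to a contracted rational curve. Near this map, $\overline T\to\mathbb P^N$ is finite. So the node on $\Lambda$ persists along a visible divisor. The contracted curve has $w=2$, so it does not persist. The divisor is therefore clean and of type (T). ∎

## 5. The induction

*Proof of Theorem 1.5.* We use induction on $(c,\dim T)$, ordered lexicographically. Let $B\subset PGL_3$ be the Borel subgroup fixing the origin and the line $y=0$. Let $W\subset\mathbb P^N$ be the closure of the image of $T$.

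By Borel's fixed point theorem, the closure of the orbit of $(W,\Theta)$ in the product of Chow varieties contains a $B$-fixed pair $(W_0,\Theta_0)$. Choose $\gamma(s)$ with this limit, and $E_0$ dominating a component of $W_0$. That component is $B$-invariant, and $\Theta_0$ is supported on $y=0$.

By Proposition 2.2(3), $\sum d_i>3\sum\deg Z_i$. So we may assume $d_1>3c_1$, where $c_1=\deg Z_1$. If $c_1=0$, then $C_1$ has no node and $d_1=d\ge2$. In every case $d_1\ge c_1+2$. By Proposition 3.1, it suffices to show that $T_1$ breaks. This holds by induction if $c_1<c$.

Suppose that $c_1=c$. Then $d_1=d$. So $T_1$ has the same dimension as $T$, its image has $B$-invariant closure, and its marked points lie over $y=0$. A general $B$-translate of a curve of degree at least two meets $L$ transversally away from the vertices and has no branch tangent to $x=0$. The punctures of $T_1$ are therefore of the four kinds of Section 4. Let $z_p$ be the multiplicity of a marked point $p$ in $Z_1$.

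*Case 1: $z_p\ge a+b$ for some $p$.* The function $\lambda_p$ of (F2) is non-constant, by torus invariance. Its differential vanishes on $H^0(K+3H-Z_1)$. A component of a general fibre of $\lambda_p$ is therefore a free family of the same defect and smaller dimension. It breaks by induction, and hence so does $T_1$.

*Case 2: $z_p\le a+b-1$ for all $p$.* Then
$$\operatorname{im}\chi\subset H^0(K+P)\subset H^0(K+3H-Z_1)\subset\operatorname{im}\chi .$$
So $T_1$ is toric, and $c=\sum_{\rm special}(a+b-1)$ by Riemann–Roch. Since $b+1\le3(a+b-1)$ at each special puncture,
$$\rho-\eta=d-\sum_{\rm special}(b+1)\ge d-3c>0 .$$
Proposition 4.1 concludes. ∎

## 6. Proofs of Theorems A and B

Theorem 1.5 produces either a node or a tail. We show that enough tails can absorb the prescribed jets, after which Harris's theorem supplies a node.

Fix a sufficient multijet $j$ of weight $c$, and omit it from the notation. Put
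$$m=\sum m_i\le c,\qquad D=\sum m_ip_i,\qquad Z=\sum(m_i+n_i-1)p_i .$$
All degrees of curves considered below are at least $3c$.

Every component of $M_{d,g}$ has dimension at least $3d+g-1-c$, by deformation theory. At a general point, $\chi$ embeds its tangent space in $H^0(K+3H-Z)$, which has exactly this dimension. So every component is a free family of defect $c$.

By Lemma 1.3, there is a dense open subset $M^\circ_{d,g}$ where the image has only ordinary nodes apart from the germs formed by the marked branches. Since $j$ is sufficient, the number of these nodes is $\binom{d-1}2-\delta(j)-g$.

### 6.1. Allowing base points

We allow base points, as in the theory of quasimaps [CKM]. Consider the following data, up to isomorphism:

- an irreducible nodal curve $C$ of arithmetic genus $g$, with distinct smooth marked points;
- a map $\iota:D\to\mathbb P^2$ isomorphic to $j$;
- a line bundle $\mathcal L$ of degree $d$ and a section $\mathbf s$ of $\mathcal E\otimes\mathcal L$. Here $\mathcal E\subset\mathcal O^3$ is the subsheaf of vectors whose restriction to $D$ lies in $\iota^*\mathcal O(-1)$.

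Let $Q_{d,g}$ be the open locus where $\mathbf s$ defines a birational map $f$, has no base point at a node and embeds a neighbourhood of each node, and where $\mathbf s\wedge d\mathbf s$ has at most $2c$ zeros on the normalisation. We write its points as $(f,\Delta)$, where $\Delta$ is the base divisor. If $b=\deg\Delta$ and $R$ is the ramification divisor of $f$, the last condition reads $2b+\deg R\le2c$. Note that $M^\circ_{d,g}\subset Q_{d,g}$.

**Lemma 6.1.** *The space $Q_{d,g}$ is smooth of dimension $3d+g-1-c$, and the nodes of the domain can be smoothed independently. The points with $\Delta=0$ are dense among those with a given number of nodes.*

*Proof.* The locally trivial deformations are governed by the complex $\mathcal A\to\mathcal E\otimes\mathcal L$, $\partial\mapsto\partial\mathbf s$. Here $\mathcal A$ is the sheaf of first order operators on $\mathcal L$ whose symbol vanishes on $D'=\sum(m_i-n_i+1)p_i$. This gives the stated expected dimension, less one for each node.

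The obstruction space is dual to the space of maps $\varphi:\mathcal E\otimes\mathcal L\to\omega$ which kill $\mathcal A\mathbf s$. At a node, the residue of $\varphi$ kills $\mathbf s$ and both tangent directions, so it is zero. Write $\mathbf s=\beta\mathbf s'$, where $\beta$ is an equation of $\Delta$. Then
$$\varphi(\mathbf w)=u\det(\mathbf s',d\mathbf s',\mathbf w/\beta),$$
where $u$ is a section of $\mathcal O(-3H+R+D-\Delta)$ on the normalisation. This bundle has degree $-3d+2b+\deg R+m<0$. So $\varphi=0$, which proves the first sentence.

Now fix the multiplicities of $\Delta$ at the marked points, and let $b_0$ be the degree of its remaining part. The map $f$ has degree $d-b$ and agrees with $\iota$ on $(D-\Delta)_+$. This problem is unobstructed by the same computation, because $3b+\deg R+m\le4c<3d$. Its dimension is therefore smaller by at least $3b-2(b-b_0)-b_0\ge b$. ∎

**Proposition 6.2.** *If $g\ge1$ and $d\ge4c$, every connected component $Q'$ of $Q_{d,g}$ contains a point with singular domain.*

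*Proof.* Suppose not. We show by induction on $i\le m$ that $Q'$ contains all pairs $(f,\Delta)$ with $\deg\Delta=i$ and $f$ in some component of $M^\circ_{d-i,g}$. For $i=0$ this follows from Lemma 6.1.

If $i<m$, then $d-i>3c$, so this component breaks by Theorem 1.5. The limit still has the jets $j$. Indeed, the reparametrisation orbit of a jet is closed among the jets of the same multiplicity: the leading coefficient controls the scaling, and unipotent orbits are closed.

In type (N), the normalised limit moves in a family of dimension $\dim M_{d-i,g-1}$, so it is general in a component of that space. Adding $\Delta$ gives a point of $Q'$ with singular domain, which we have excluded.

In type (T), the limit is a map $f'$ with a tail at $q$. The tail accounts for at most two parameters, so $f'$ is general in a component of $M_{d-i-1,g}$. Contracting the tail to a base point shows that $(f',\Delta+q)\in Q'$. This completes the induction.

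For $i=m$, take $\Delta=D$. Then $\mathbf s$ vanishes on $D$, so the jet condition on $f$ is vacuous. We may therefore deform $f$ within $Q'$ among all birational maps of degree $d-m$ and genus $g$ with $\deg R\le c-m$. By Harris's theorem these maps form an irreducible variety. By Severi's smoothing of nodes, its closure contains immersions of irreducible one-nodal curves with nodal image. This again gives a point of $Q'$ with singular domain, a contradiction. ∎

### 6.2. Rational curves and monodromy

*Proof of Theorem B.* We begin with $g=0$. Fix $\iota$, pairwise distinct points $a_1,a_1',\dots,a_l,a_l'\in\mathbb P^1\setminus D$, and points $y_1,\dots,y_l\in\mathbb P^2$. The conditions $f|_D=\iota$ and $f(a_i)=f(a'_i)=y_i$ are linear on triples of binary forms of degree $d$. They are independent for $l\le6$, because $d\ge4c\ge m+11$.

Taking $l=0$ shows that $M_{d,0}$ is irreducible. It is non-empty: a general solution has no base point, and by the case $l=1$ it identifies only finitely many pairs of points. For $l\le6$, the space of curves in $M^\circ_{d,0}$ with $l$ ordered nodes is irreducible too.

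So the monodromy group of the nodes is $6$-transitive, or is the full symmetric group if there are at most six nodes. A finite $6$-transitive permutation group contains the alternating group [Ca]. The monodromy is therefore transitive on the subsets of any given size. Consequently, the points of $Q_{d,g}$ obtained from a curve of $M^\circ_{d,0}$ by gluing the two branches at $g$ of its nodes form a non-empty connected set $\Sigma_g$.

We prove by induction on $g$ that $Q_{d,g}$ is connected. Let $Q'$ be a connected component, with $g\ge1$. By Proposition 6.2 and Lemma 6.1, it contains a curve of $M^\circ_{d,g-1}$ with one node glued. The pairs (curve, node) form a finite étale cover of the irreducible variety $M^\circ_{d,g-1}$. So $Q'$ contains a whole component of this cover.

Let the curve tend to a point of $\Sigma_{g-1}$. Its nodes tend to the unglued nodes of the rational curve, since those nodes persist and the two numbers agree. Thus $Q'$ meets $\Sigma_g$. Hence $Q_{d,g}$ is connected and smooth, and $M_{d,g}$ is non-empty and irreducible. ∎

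### 6.3. Conclusion

*Proof of Theorem A.* Consider a singular germ of multiplicity $e$, in coordinates such that $x=0$ is tangent to no branch. It has $e$ Puiseux roots $y=\alpha(x)$. Its topological type is equivalent to the data of the contact orders $\operatorname{ord}(\alpha-\alpha')$ and the partition of the roots into branches [Wa].

For a root $\alpha$ of the $i$-th branch, of multiplicity $n_i$, put
$$\kappa_i=\max_{\alpha'\ne\alpha}\operatorname{ord}(\alpha-\alpha'),\qquad m_i=\lfloor n_i\kappa_i\rfloor+1 .$$
Changing the parametrisations by $O(\zeta^{m_i})$ changes no contact order. So these jets determine the topological type, and they form a sufficient multijet.

All contact orders are at least $1$, and their sum over ordered pairs is the order $\mu+e-1$ of the discriminant. Hence $\mu+e-1\ge\sum n_i\kappa_i+e(e-2)$. The weight of the multijet therefore satisfies
$$4\le2e\le\sum(m_i+n_i-1)\le\mu+3-(e-2)^2=w(S).$$

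These multijets can be taken in an irreducible family. Choose the roots $\alpha_i$, one for each branch, successively, so that each has the greatest possible contact with one of the previous ones. By the ultrametric inequality, each pair then realises the maximal contact between its two branches. The type is now expressed by the vanishing of some coefficients, the equality of others, and open conditions. So the truncated roots range over an open subset of a vector space.

Move the $r$ germs independently by $PGL_3$, keeping their base points distinct. This gives an irreducible variety $\mathcal J$ parametrising sufficient multijets of weight $c\le\sum w(S_i)$.

The space of pairs $(j,f)$ with $j\in\mathcal J$ and $f\in M^\circ_{d,g}(j)$ is smooth over $\mathcal J$, by the vanishing of obstructions in Lemma 6.1. Its fibres are non-empty and irreducible by Theorem B, so it is irreducible. For $g=\binom{d-1}2-\sum\delta(S_i)-n$, its image in $\mathbb P^N$ is $V_d(S_1,\dots,S_r,nA_1)$. ∎

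## 7. Comments on Theorem A and its proof

The bound has the right order of growth. For every $d\ge8$, Degtyarev [De] constructs irreducible curves of degree $d$ with a point of multiplicity $d-3$ which share their singularities but lie in different equisingular deformation families. Such a curve has at most $2d-4$ singular points and total Milnor number at most $(d-1)(d-2)$. Its total weight is therefore less than $13d$. So no sublinear function of the total weight can replace $4\sum w(S_i)$.

We do not expect the constant $4$ to be optimal. Zariski's sextics show only that it must exceed $1/5$. In particular, we do not recover Kang's theorem in low degree, and Theorem A does not cover four cusps in degrees below $80$.

Finally, Section 6.3 uses only that the multijets form an irreducible family. The conclusion of Theorem A therefore also holds for analytic types, with $w(S_i)$ replaced by the weight of any multijet which determines the analytic type. One takes the orbit of this multijet under the connected group of jets of local coordinate changes.
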